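\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{lettercorollary}[lettertheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Cantor}{\mathfrak{C}}
\newcommand{\Free}{\mathfrak{F}}
\newcommand{\nil}{\mathfrak{n}}
\newcommand{\Ch}{\mathcal{C}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Sym}{Sym}
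\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolic groups and non-embedding in $nV$]{Action graphs, hyperbolic groups, and non-embedding in the Brin--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no Brin--Thompson group $nV$ contains every hyperbolic group. First we bound from below the asymptotic dimension of all infinite covers of certain high-dimensional expanders. Then we construct such expanders, in every dimension, with hyperbolic fundamental group. Comparing with the action graphs of subgroups of $nV$, we obtain for each $n$ a non-elementary torsion-free hyperbolic group all of whose homomorphisms to $nV$ have finite image. In particular, some hyperbolic groups do not embed in $2V$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Cantor=\{0,1\}^\N$. The Brin--Thompson group $nV$ consists of the homeomorphisms of $\Cantor^n$ that, near each point, have the form $(u_1\kappa_1,\dots,u_n\kappa_n)\mapsto(v_1\kappa_1,\dots,v_n\kappa_n)$ for some finite words $u_i,v_i$. These groups were introduced in \cite{brin}. They are finitely presented and simple, and $1V$ is Thompson's group $V$.

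The groups $V$ and $2V$ differ sharply in their hyperbolic subgroups. An infinite hyperbolic group with property~(T) cannot embed in $V$ \cite{farley}, and it was recently shown that closed hyperbolic surface groups cannot either \cite{vfree}. On the other hand, Belk, Bleak, and Matucci embedded each virtually special group in some $nV$ \cite{bbm}, and Salo's embedding of right-angled Artin groups shows that $n=2$ suffices \cite{salo}. By \cite{agol,hw}, every cocompactly cubulated hyperbolic group therefore embeds in $2V$. Since every hyperbolic group embeds in some finitely presented simple group \cite{bbmz}, one is led to ask whether they all embed in $2V$, or at least in $nV$ for one fixed $n$. Our first main result is that they do not.

\begin{lettertheorem}\label{thrm:non_embed}
For every $n\ge 1$ there is a non-elementary torsion-free hyperbolic group $G$ such that every homomorphism $G\to nV$ has finite image.
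\end{lettertheorem}

As far as we know, no hyperbolic group had been shown not to embed in $2V$. The usual obstructions for $V$ are unavailable: $2V$ has distorted elements and no proper action on a CAT(0) cube complex \cite{cs}, and for large $n$ the group $nV$ itself has property~(T) \cite{fss}.

Our approach comes from the work of Hyde, Skipper, and Zaremsky \cite{hsz} on action graphs of subgroups of $V$. They map such a graph injectively into a quasi-tree of prefix moves, which bounds its asymptotic dimension, and they combine that bound with a uniform statement about its first homology. For $nV$ the first step gives the bound $n$, a bound already exploited by Matte Bon \cite{mattebon}. We combine it with a uniform statement about cohomology in degrees $1,\dots,n$. The difficulty is that an action graph can be much smaller than a Cayley graph, and hyperbolic groups have a great many quotients, so it is not enough for $G$ itself to have large dimension. What we need is the following.

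\begin{lettertheorem}\label{thrm:schreier}
For every $d\ge 2$ there is a torsion-free hyperbolic group $G_d$ of cohomological dimension $d$ such that the Schreier graph of every infinite-index subgroup of $G_d$ has asymptotic dimension at least $d$. In particular, every infinite quotient of $G_d$ has asymptotic dimension at least $d$.
\end{lettertheorem}

\medskip

The groups $G_d$ are fundamental groups of complexes that are both negatively curved and highly expanding. A simplicial complex is \emph{$7$-large} if it is flag and has no induced cycle of length $4$, $5$, or $6$.

\begin{lettertheorem}\label{thrm:complex}
For every $d\ge 2$ and $\varepsilon>0$ there is a finite, connected, pure $d$-dimensional, $7$-large simplicial complex in which all links of positive dimension are connected, and all $1$-dimensional links are regular bipartite graphs whose normalized second eigenvalue is at most $\varepsilon$.
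\end{lettertheorem}

Januszkiewicz and \'Swi\k{a}tkowski built $7$-large complexes of all dimensions from simplices of finite groups with many retractions \cite{js}; see also \cite{abjlms}. Kaufman and Oppenheim built complexes of all dimensions with expanding links from unipotent groups \cite{ko}. In dimension $2$, unipotent groups were already known to give negative curvature and expansion together \cite{cckw}. We borrow from all of these. The retractions in \cite{js} keep some conjugates of a generator and kill the others. Ours instead rescale the conjugates by a polynomial of degree four. This still rules out short cycles, and it keeps the nilpotency class bounded, which gives expansion.

Garland's method \cite{garland,dj} then yields hyperbolic groups with arbitrarily high degrees of the higher property~(T) of Bader and Sauer \cite{bs}.

\begin{lettercorollary}\label{cor:higher_T}
We have $H^k(G_d;\pi)=0$ for every unitary representation $\pi$ and all $1\le k\le d-1$.
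\end{lettercorollary}

\section{Action graphs}\label{sec:action}

All actions are on the left. Let $G$ be a group with a finite symmetric generating set $S$. The \emph{action graph} of a $G$-orbit has that orbit as its vertex set, with an edge from $x$ to $sx$ for each $s\in S$. It is the Schreier graph of a point stabilizer, and we give it the path metric.

\begin{definition}[Asymptotic dimension]\label{def:asdim}
A metric space $X$ has $\asdim X\le n$ if for every $r$ there is a partition of $X$ into sets of uniformly bounded diameter such that each subset of diameter at most $r$ meets at most $n+1$ of them.
\end{definition}

Asymptotic dimension is a quasi-isometry invariant, is at most $1$ for trees, and is subadditive under products \cite{bd}. The next lemma is known \cite{mattebon}. We give the argument used for $V$ in \cite{hsz}, whose last step goes back to \cite{bst}.

\begin{lemma}\label{lem:upper}
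If a finitely generated group acts on $\Cantor^n$ through a homomorphism to $nV$, then the action graph $\Gamma$ of each orbit has $\asdim\Gamma\le n$.
\end{lemma}

\begin{proof}
Join each $\kappa\in\Cantor$ by edges to $0\kappa$ and $1\kappa$. Every component of this graph is a quasi-tree of bounded degree \cite[Lemma~1.3]{hsz}. An orbit in $\Cantor^n$ lies in a product $T$ of $n$ components, and $\asdim T\le n$. The generators involve only finitely many prefix replacements, so the inclusion of the vertex set of $\Gamma$ into $T$ is $L$-Lipschitz for some $L$.

Given $r$, partition $T$ as in Definition~\ref{def:asdim} at scale $Lr$, and restrict this partition to $\Gamma$. The parts have uniformly bounded cardinality. Subdivide each part into its classes under the equivalence relation generated by being within distance $r$ in $\Gamma$. The new parts have uniformly bounded diameter. A set of diameter at most $r$ meets at most $n+1$ old parts, and at most one new part inside each.
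\end{proof}

\begin{proposition}\label{prop:finite_image}
Let $n\ge1$, and let $G$ be a finitely generated group all of whose infinite Schreier graphs have asymptotic dimension greater than $n$. Then every homomorphism $G\to nV$ has finite image.
\end{proposition}

\begin{proof}
Let $\kappa\in\Cantor^n$. By Lemma~\ref{lem:upper}, its stabilizer $H$ has finite index in $G$. An element of $H$ acts near $\kappa$ by replacing prefixes $u_i$ with prefixes $v_i$, and both are prefixes of the $i$th coordinate of $\kappa$. The tuple $(|v_i|-|u_i|)_i$ defines a homomorphism $H\to\Z^n$, and each element of its kernel fixes a neighborhood of $\kappa$ pointwise.

If this homomorphism were non-trivial then $H$ would surject onto $\Z$. The Schreier graph in $G$ of the kernel of that surjection would have a free cocompact action of $\Z$, and so would be infinite of asymptotic dimension $1$. This is excluded. Since $H$ is finitely generated, all of $H$ therefore fixes one neighborhood of $\kappa$ pointwise. Finitely many such neighborhoods cover $\Cantor^n$, and the intersection of the corresponding stabilizers is a finite-index subgroup that acts trivially.
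\end{proof}

\section{Covers of coset complexes}\label{sec:covers}

Let $I$ be a finite set and $p$ a prime. Let $P$ be a finite group generated by subgroups $P_i$ ($i\in I$) of order $p$. For $J\subseteq I$ write $P_J=\langle P_j\mid j\in J\rangle$, and assume that $P_J\cap P_K=P_{J\cap K}$ for all $J$ and $K$. Write $H_i=P_{I\setminus i}$.

\begin{definition}[Coset complex]
The \emph{coset complex} $Y(P)$ has a vertex of \emph{type} $i$ for each coset $gH_i$, and a set of vertices spans a simplex if the cosets have a common element.
\end{definition}

The maximal simplices, called \emph{chambers}, correspond to the elements of $P$. The simplices whose set of types is $I\setminus J$ correspond to the cosets of $P_J$, and their links are copies of $Y(P_J)$. In any cover of $Y(P)$, the set of chambers containing such a simplex is called a \emph{$J$-residue}. It maps bijectively to a coset of $P_J$.

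\begin{definition}[Almost orthogonal]
For $i\ne j$, let $E_i$, $E_j$, and $E_{ij}$ be the orthogonal projections of $\ell^2(P_{\{i,j\}})$ onto the functions that are right-invariant under $P_i$, $P_j$, and $P_{\{i,j\}}$ respectively. Call $P$ \emph{$\varepsilon$-orthogonal} if $\|E_iE_j-E_{ij}\|\le\varepsilon$ for all $i\ne j$.
\end{definition}

This norm is the normalized second eigenvalue of the bipartite graph $Y(P_{\{i,j\}})$. The goal of this section is the following.

\begin{theorem}\label{thrm:covers}
For each $d\ge2$ there is $\varepsilon>0$ with the following property. If $|I|=d+1$, $p\ge1/\varepsilon$, and $P$ is $\varepsilon$-orthogonal, then every infinite connected cover $X$ of $Y(P)$ has $\asdim X\ge d$.
\end{theorem}

For the rest of the section, fix such $P$ and $X$ with $I=\{0,\dots,d\}$. We will shrink $\varepsilon$ finitely many times, depending only on $d$. Constants implicit in $O(\cdot)$ depend only on $d$, and cochains have complex coefficients.

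Let $\Ch$ be the set of chambers of $X$. For $J\subsetneq I$, let $E_J$ be the projection of $\ell^2(\Ch)$ that averages over $J$-residues, and set $E_I=0$. For every $J\subseteq I$ we have $\im E_J=\bigcap_{j\in J}\im E_j$. For $J\ne I$ this holds because the $P_j$ generate $P_J$, and for $J=I$ it then follows because $X$ is connected and infinite. The next two lemmas are a form of Garland's method in the spirit of \cite{dj}.

\begin{lemma}\label{lem:commute}
There is $\eta=O(\varepsilon)$ such that
\begin{equation}\label{eq:commute}
\|E_JE_K-E_{J\cup K}\|\le\eta\quad\text{for all }J,K\subseteq I.
\end{equation}
\end{lemma}

\begin{proof}
Write $Q_i=1-E_i$. Splitting $\ell^2(\Ch)$ along $\{i,j\}$-residues gives $\|E_iE_j-E_{\{i,j\}}\|\le\varepsilon$. On $\ker E_{\{i,j\}}$ we thus have $\|E_i+E_j\|\le1+\varepsilon$, so the non-zero spectrum of $Q_i+Q_j$ lies in $[1-\varepsilon,2]$. Hence $(Q_i+Q_j)^2\ge(1-\varepsilon)(Q_i+Q_j)$, that is,
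\[
Q_iQ_j+Q_jQ_i\ge-\varepsilon(Q_i+Q_j).
\]
Summing, $\Delta_J=\sum_{j\in J}Q_j$ satisfies $\Delta_J^2\ge(1-d\varepsilon)\Delta_J$. Its kernel is $\im E_J$, so once $d\varepsilon\le1/2$ we get
\[
\|(1-E_J)v\|^2\le2\sum_{j\in J}\|Q_jv\|^2\quad\text{for all }v.
\]
Let $T$ be a product of at most $2d+2$ of the $E_j$ with $j\in J$, in which each of them occurs. The $E_j$ commute up to $2\varepsilon$, so $Q_jT=O(\varepsilon)$ for $j\in J$. Therefore $T-E_J=(1-E_J)T=O(\varepsilon)$. Now apply this to $\prod_{j\in J}E_j$, to $\prod_{k\in K}E_k$, and to the product of these two operators.
\end{proof}

We will use the next lemma for several families of projections, so we state it abstractly. Suppose $E_J$ ($J\subseteq I$) are orthogonal projections of a Hilbert space, with $E_\emptyset=1$, $E_I=0$, and $\im E_K\subseteq\im E_J$ whenever $J\subseteq K$. Let $C^k$ be the space of alternating families $(f_T)_{T\in I^{k+1}}$ with $f_T\in\im E_{I\setminus T}$, and let $C^{-1}=0$. Write $T_a$ for the tuple $T=(t_0,t_1,\dots)$ with $t_a$ deleted, and define $(\delta f)_T=\sum_a(-1)^af_{T_a}$.

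\begin{lemma}\label{lem:exact}
There is $\eta_0>0$, depending only on $d$, such that if \eqref{eq:commute} holds with $\eta\le\eta_0$ then $(C^*,\delta)$ is exact at $C^k$ for $0\le k\le d-1$.
\end{lemma}

\begin{proof}
Set $R_i=E_iQ_{i-1}\cdots Q_0$, so that $\sum_iR_i=1-Q_d\cdots Q_0$. Define $h\colon C^k\to C^{k-1}$ by
\[
(hf)_U=E_{I\setminus U}\sum_iR_if_{iU}.
\]
Let $f\in C^k$ be a cocycle of norm $1$. The equation $(\delta f)_{iT}=0$ says that $f_T=\sum_a(-1)^af_{iT_a}$. Applying $R_i$ and summing over $i$ gives
\[
f_T-Q_d\cdots Q_0f_T=\sum_a(-1)^a\sum_iR_if_{iT_a}.
\]
Since $k<d$, some $j\in I$ does not occur in $T$. Then $Q_jf_T=0$, so the left side is $f_T+O(\eta)$. On the right, $f_{iU}$ is fixed by $E_{I\setminus(U\cup i)}$, so \eqref{eq:commute} shows that $R_if_{iU}$ is within $O(\eta)$ of $\im E_{I\setminus U}$. The right side is therefore $(\delta hf)_T+O(\eta)$. Thus $\delta h$, as an operator on the closed subspace of cocycles, is within $O(\eta)$ of the identity. For small $\eta$ it is invertible, and so every cocycle is a coboundary.
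\end{proof}

For our projections, $C^*$ is the complex of $\ell^2$-cochains of $X$: a function on the simplices of type $T$ is the same as a function on $\Ch$ that is constant on $(I\setminus T)$-residues. We need to pass from $\ell^2$-cochains to finitely supported ones. The plan is to delete a finite set of chambers in such a way that Lemma~\ref{lem:exact} applies to what is left. The use of a hierarchy of density thresholds below is in the spirit of the fat faces of \cite{ek}.

\begin{lemma}\label{lem:closure}
Fix $0<\theta<1$. If $\varepsilon$ is small enough in terms of $d$ and $\theta$, then there is a constant $C$ such that every finite $B_0\subseteq\Ch$ lies in a set $B\subseteq\Ch$ with the following properties: $|B|\le C|B_0|$, and every residue $R\not\subseteq B$ satisfies $|R\cap B|\le\theta|R|$.
\end{lemma}

\begin{proof}
Set $m=2^{d+1}$ and $\theta_k=\theta(4m)^{-k}$, and assume $1/p\le\theta_{d+1}$. Start with $B=B_0$. For $\emptyset\ne J\subsetneq I$, call a $J$-residue $R$ \emph{crowded} if $R\not\subseteq B$ and $|R\cap B|>\theta_{|J|}|R|$. As long as a crowded residue exists, choose one with $|J|$ maximal and add it to $B$. It suffices to show that $|B|\le C|B_0|$ after any finite number of steps, since then the process stops.

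After some number of steps, let $A_J$ be the union of the $J$-residues chosen so far. Write $a_J=|A_J|$ and $a=\sum_Ja_J$. We first claim that
\begin{equation}\label{eq:density}
E_M\mathbf 1_{A_K}\le2\theta_{|M|}\quad\text{pointwise, whenever }\emptyset\ne K\subsetneq M\subseteq I.
\end{equation}
This is trivial for $M=I$. Otherwise, let $R$ be an $M$-residue meeting $A_K$, and consider the last time a $K$-residue in $R$ was chosen. At that time $R$ was neither crowded nor contained in $B$, so $B$ had density at most $\theta_{|M|}$ in $R$. The chosen residue has density $|P_K|/|P_M|\le1/p$ in $R$, and the claim follows.

When a $J$-residue is chosen, more than a fraction $\theta_{|J|}$ of it already lies in $B$. Those chambers lie in $B_0$ or in sets $A_K$ with $K\not\supseteq J$, because for $K\supseteq J$ a $K$-residue contains every $J$-residue it meets. If $K$ and $J$ are incomparable, then \eqref{eq:commute} and \eqref{eq:density} give
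\[
|A_J\cap A_K|=\langle\mathbf 1_{A_J},E_JE_K\mathbf 1_{A_K}\rangle\le2\theta_{|J|+1}a_J+\eta a.
\]
There are at most $m$ such $K$, and $2m\theta_{|J|+1}=\theta_{|J|}/2$. Summing over the chosen $J$-residues, which are disjoint, we get
\[
\theta_{|J|}a_J\le|B_0|+\sum_{\emptyset\ne K\subsetneq J}a_K+\tfrac12\theta_{|J|}a_J+m\eta a.
\]
By induction on $|J|$ this yields $a\le C_0(|B_0|+m\eta a)$, where $C_0$ depends only on $d$ and $\theta$. Once $C_0m\eta\le1/2$ we have $|B|\le|B_0|+a\le(1+2C_0)|B_0|$.
\end{proof}

\begin{proposition}[Uniform cofilling]\label{prop:cofill}
If $\varepsilon$ is small enough then there is a constant $C'$ with the following property. For $1\le k\le d-1$, every $k$-cocycle $\omega$ on $X$ with finite support $S$ is the coboundary of a cochain supported on at most $C'|S|$ simplices, all within distance $C'|S|$ of $S$.
\end{proposition}

\begin{proof}
We may assume $\eta_0<1$ and $\eta\le\eta_0/2$. Apply Lemma~\ref{lem:closure} with $\theta=\eta_0/8$ to the set $B_0$ of chambers containing a simplex of $S$. Let $\Omega=\Ch\setminus B$, and let $X'$ be the subcomplex of $X$ formed by the chambers in $\Omega$ and their faces. Then $\omega$ vanishes on $X'$.

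For $J\ne I$, let $E'_J$ be the projection of $\ell^2(\Omega)$ that averages over the sets $R\cap\Omega$, for $R$ a $J$-residue, and set $E'_I=0$. The cochain complex associated to these projections is the $\ell^2$-cochain complex of $X'$. Let $\Pi$ be the projection of $\ell^2(\Ch)$ onto $\ell^2(\Omega)$. On $\ell^2(R\cap\Omega)$ the operator $\Pi E_J\Pi$ equals $\frac{|R\cap\Omega|}{|R|}E'_J$, and $(1-\Pi)E_J\Pi$ has norm $\sqrt{|R\cap B||R\cap\Omega|}/|R|$. Hence
\[
\|E'_J-\Pi E_J\Pi\|\le\theta\qquad\text{and}\qquad\|(1-\Pi)E_J\Pi\|\le\sqrt\theta.
\]
It follows that $\|E'_JE'_K-E'_{J\cup K}\|\le\eta+4\theta\le\eta_0$. Thus Lemma~\ref{lem:exact} applies to both $X$ and $X'$.

Write $\omega=\delta\alpha$ with $\alpha$ an $\ell^2$-cochain on $X$. The restriction of $\alpha$ to $X'$ is a cocycle, so it equals $\delta\beta$ for a cochain $\beta$ on $X'$ (with $\beta=0$ if $k=1$). Extend $\beta$ by zero and set $\alpha'=\alpha-\delta\beta$. Then $\delta\alpha'=\omega$, and $\alpha'$ vanishes on $X'$. So $\alpha'$ is supported on faces of chambers in $B$. Since $X$ has bounded degree, there are at most $C'|S|$ of these, for a suitable $C'$.

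Finally, call two $(k-1)$-simplices adjacent if they lie in a common $k$-simplex, and split the support of $\alpha'$ into components accordingly. The restriction of $\alpha'$ to a component containing no face of a simplex in $S$ is a cocycle, and can be discarded. The remaining components lie within distance $C'|S|$ of $S$.
\end{proof}

The last step is a chain homotopy argument of the kind Gromov used to prove topological overlap \cite{gromov}.

\begin{proof}[Proof of Theorem~\ref{thrm:covers}]
Suppose $\asdim X\le d-1$, and partition the vertices of $X$ as in Definition~\ref{def:asdim} with $r=1$. Let $Z$ be the complex whose vertices are the parts, and whose simplices are the sets of parts met by a simplex of $X$. Then $\dim Z\le d-1$, $Z$ has bounded degree, and the fibers of the natural simplicial map $\phi\colon X\to Z$ contain boundedly many vertices.

Identify each oriented simplex $\sigma$ of $Z$ with its indicator cochain. By downward induction on $k=d-1,\dots,1$, we define $(k-1)$-cochains $h(\sigma)$ on $X$, for the $k$-simplices $\sigma$ of $Z$, such that
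\[
\phi^*\sigma=\delta h(\sigma)+h(\delta\sigma).
\]
We also require the support of $h(\sigma)$ to have bounded size, and to be mapped by $\phi$ to within a bounded distance of $\sigma$, uniformly in $\sigma$. This lets us extend $h$ to arbitrary cochains on $Z$ by locally finite sums. Start with $h=0$ in degrees at least $d$, where $Z$ has no simplices. If $h$ is defined above degree $k$, then $\omega=\phi^*\sigma-h(\delta\sigma)$ satisfies
\[
\delta\omega=\phi^*\delta\sigma-\delta h(\delta\sigma)=h(\delta\delta\sigma)=0.
\]
Its support has bounded size and maps near $\sigma$. For $k\ge1$, Proposition~\ref{prop:cofill} therefore supplies $h(\sigma)$.

For $k=0$, the same $\omega$ is a finitely supported $0$-cocycle on the infinite connected complex $X$, so it is zero. Thus $\phi^*=h\delta$ on all $0$-cochains of $Z$. Evaluating on the constant function $1$ gives $1=0$, a contradiction.
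\end{proof}

\section{Coset complexes without short cycles}\label{sec:construction}

We now construct the groups $P$, starting with their Lie algebras. Fix a prime $p$. For a finite set $I$, let $\Free_I$ be the free Lie algebra over $\Fp$ on generators $X_i$ ($i\in I$), graded by $\N^I$. We call the $i$th component of the degree the \emph{$i$-degree}. Set $D_0=D_1=1$ and $D_{m+1}=D_m+4D_m^2$. By induction on $|I|$ we will define graded quotients $L_I$ of $\Free_I$ such that:
\begin{itemize}
\item[(L1)] for $J\subseteq I$, the inclusion $\Free_J\to\Free_I$ induces an embedding $L_J\to L_I$;
\item[(L2)] $L_I$ vanishes in total degrees greater than $D_{|I|}$.
\end{itemize}
Given (L1), we identify $L_J$ with the sum of the homogeneous components of $L_I$ whose degree is supported in $J$. Setting $X_c=0$ defines a retraction $\rho_c\colon L_I\to L_{I\setminus c}$.

For $|I|\le1$ take $L_I=\Free_I$. Now let $|I|\ge2$, and let $b\ne c$ be elements of $I$. Let $\partial_c$ be the derivation of $L_{I\setminus b}$ that multiplies each homogeneous element by its $c$-degree. Adjoin a vector $\xi$ of degree zero to form the graded $L_{I\setminus b}$-module
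\[
A=\Fp\xi\oplus L_{I\setminus b},\qquad Z\cdot\xi=\partial_cZ,\qquad Z\cdot Z'=[Z,Z'].
\]
This is the classical way to obtain an affine action from a derivation. Set $\zeta=\xi^{\otimes4}\in A^{\otimes4}$, and note that $L_{I\setminus\{b,c\}}$ annihilates $\zeta$. Let $\nil_k$ be the part of $L_{I\setminus c}$ of $b$-degree $k$, and define a graded Lie algebra
\[
W=\bigoplus_{k\ge1}\nil_k\otimes\Sym^k(A^{\otimes4}),\qquad[u\otimes s,u'\otimes s']=[u,u']\otimes ss'.
\]
The algebra $L_{I\setminus b}$ acts on $W$ by the derivations $Z\cdot(u\otimes s)=[\rho_cZ,u]\otimes s+u\otimes(Z\cdot s)$. Let $M^I_{bc}=W\rtimes L_{I\setminus b}$.

\begin{definition}[The algebra $L_I$]
Let $\pi_{bc}\colon\Free_I\to M^I_{bc}$ send $X_b$ to $X_b\otimes\zeta\in W$, and send $X_j$ to $X_j\in L_{I\setminus b}$ for $j\ne b$. Define $L_I=\Free_I/\bigcap_{b\ne c}\ker\pi_{bc}$.
\end{definition}

\begin{lemma}
The algebra $L_I$ is graded and satisfies \textup{(L1)} and \textup{(L2)}.
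\end{lemma}

\begin{proof}
Each $\pi_{bc}$ preserves degrees. With $D=D_{|I|-1}$, we have $\nil_k=0$ for $k>D$, so total degrees in $M^I_{bc}$ are at most $D+4D^2$. This gives (L2).

Let $J\subsetneq I$. We check that each $\pi_{bc}$, restricted to $\Free_J$, factors through $L_J$. If $b\notin J$, then the restriction is the natural map to $L_{I\setminus b}$, and we use induction. If $b,c\in J$, then the embeddings $L_{J\setminus b}\to L_{I\setminus b}$ and $L_{J\setminus c}\to L_{I\setminus c}$ induce a homomorphism $M^J_{bc}\to M^I_{bc}$ compatible with the two maps $\pi_{bc}$. If $b\in J$ and $c\notin J$, consider the linear map $L_{I\setminus c}\to M^I_{bc}$ that is the inclusion on $L_{I\setminus\{b,c\}}$ and sends $u\in\nil_k$ to $u\otimes\zeta^k$ for $k\ge1$. It is a homomorphism since $L_{I\setminus\{b,c\}}$ annihilates $\zeta$, and it agrees with $\pi_{bc}$ on generators, so again we use induction.

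Thus $L_J\to L_I$ is well defined. For $b\notin J$, its composite with $L_I\to M^I_{bc}\to L_{I\setminus b}$ is injective by induction. This gives (L1).
\end{proof}

From now on assume $|I|\ge2$ and $p>D_{|I|}$, so in particular $p>5$. We use the Lazard correspondence \cite[Chapters~9 and~10]{khukhro}: the Baker--Campbell--Hausdorff formula makes a Lie algebra over $\Fp$ of nilpotency class less than $p$ into a group, with the same subobjects and homomorphisms, and conjugation by $Z$ is $\exp(\operatorname{ad}Z)$. The actions above exponentiate compatibly with tensor products, since all total degrees involved are less than $p$.

Let $P$ be the finite group corresponding to $L_I$. Write $x_i(t)=tX_i$ and $P_i=\{x_i(t)\mid t\in\Fp\}$. Then $P_J$ is the group corresponding to $L_J$, so $P_J\cap P_K=P_{J\cap K}$ and we are in the setting of Section~\ref{sec:covers}. Each $\rho_i$ is a retraction of groups $P\to H_i$.

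\begin{lemma}\label{lem:orthogonal}
The group $P$ is $\sqrt2\,p^{-1/8}$-orthogonal.
\end{lemma}

\begin{proof}
Let $Q=P_{\{i,j\}}$. When $|I|=2$ the algebra $W$ is abelian, so $L_{\{i,j\}}$ is metabelian, of class at most $D_2=5$. Thus $Q'$ is the additive group of the derived algebra, and the elements $x_i(s)x_j(t)$ form a transversal for it. Decompose $\ell^2(Q)$ into the subspaces $\{f\mid f(zg)=\chi(z)f(g)\text{ for all }z\in Q'\}$, where $\chi$ runs over the characters of $Q'$. These are preserved by $E_i$ and $E_j$. For trivial $\chi$ we have $E_iE_j=E_{ij}$.

Suppose $\chi$ is non-trivial, so that $E_{ij}=0$. A function in $\im E_j$ is determined by its values on the $x_i(s)$, and one in $\im E_i$ by its values on the $x_j(t)$. Write $x_i(s)x_j(t)=z(s,t)x_j(t)x_i(s)$. Computing inner products on the transversal shows that $\|E_iE_j\|$ is the norm of the $p\times p$ matrix $M=(\chi(z(s,t))/p)_{s,t}$.

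Let $\psi$ be a non-trivial additive character of $\Fp$. Then $\chi(z(s,t))=\psi(q(s,t))$ for a polynomial $q$ of degree at most $5$ that vanishes when $s=0$ or $t=0$. The $z(s,t)$ generate $Q'$, so $q\ne0$. Now
\[
\|M\|^4\le\tr\big((MM^*)^2\big)=p^{-4}\sum_{s,s',t,t'}\psi\big(q(s,t)-q(s',t)+q(s',t')-q(s,t')\big).
\]
Setting $s'=t'=0$ shows that the polynomial in this sum is non-constant, say of degree $m\le5<p$. Choose a direction in $\Fp^4$ in which its top homogeneous part is non-zero. On each line in this direction it has degree exactly $m$, so by Weil's bound \cite[Theorem~5.38]{ln} the sum over the line has absolute value at most $(m-1)\sqrt p$. Hence $\|M\|^4\le4/\sqrt p$.
\end{proof}

Our next goal is to prove that $Y(P)$ is $7$-large. Let $\widehat P$ be the direct limit of the groups $P_J$ for $J\subsetneq I$, and let $\Lambda$ be the kernel of $\widehat P\to P$. We regard each $H_i$ as a subgroup of $\widehat P$, and each $\rho_i$ also as a retraction $\widehat P\to H_i$.

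\begin{definition}[Sites]
Fix $b\in I$, and let $N$ be the kernel of $\rho_b\colon\widehat P\to H_b$. For $c\ne b$, a \emph{site of type $c$} is a coset $w=hP_{I\setminus\{b,c\}}$ with $h\in H_b$. Associated to it is the subgroup
\[
N_w=h(H_c\cap N)h^{-1}=\langle gP_bg^{-1}\mid g\in w\rangle\le N.
\]
\end{definition}

\begin{lemma}\label{lem:separate}
Let $w_1=P_{I\setminus\{b,c\}}$, and let $A$ be the module defined above for the pair $(b,c)$. For every site $w$ disjoint from $w_1$, there is a linear functional $\lambda$ on $A$ with $\lambda(\xi)=1$ and $\lambda(h\xi)=0$ for all $h\in w$.
\end{lemma}

\begin{proof}
The element of $H_b$ corresponding to $Z\in L_{I\setminus b}$ sends $\xi$ to $\xi+(1+\frac12\operatorname{ad}Z+\cdots)\partial_cZ$. It therefore fixes $\xi$ if and only if $\partial_cZ=0$. All degrees are less than $p$, so the stabilizer of $\xi$ is exactly $w_1$.

Write $w=gP_{I\setminus\{b,a\}}$, where $a=c$ is allowed, and let $U=\Fp\xi\oplus L_{I\setminus\{b,a\}}$. Then $w\xi\subseteq gU$, so it suffices to show that $\xi\notin gU$. Extend $\rho_a$ to a projection $A\to U$ fixing $\xi$. It satisfies $\rho_a(hv)=\rho_a(h)\rho_a(v)$ for $h\in H_b$ and $v\in A$. If $g^{-1}\xi\in U$, then $g^{-1}\xi=\rho_a(g)^{-1}\xi$, so $g\rho_a(g)^{-1}$ fixes $\xi$. This element would lie in both $w$ and $w_1$, a contradiction.
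\end{proof}

\begin{proposition}[Retractions]\label{prop:retract}
Given sites $w_1,\dots,w_r$ with $r\le5$, there is a homomorphism $\tau\colon N\to N_{w_1}$ that is trivial on $\Lambda$, is the identity on $N_{w_1}$, and satisfies $\tau(N_{w_s})\le N_{w_s}$ for all $s$.
\end{proposition}

\begin{proof}
After repeating sites and conjugating by an element of $H_b$, we may assume that $r=5$ and $w_1=P_{I\setminus\{b,c\}}$. For $2\le s\le5$ choose a functional $\lambda_s$ on $A$ with $\lambda_s(\xi)=1$, using Lemma~\ref{lem:separate} whenever $w_s$ is disjoint from $w_1$. Let $\lambda=\lambda_2\otimes\dots\otimes\lambda_5$, and set $f(h)=\lambda(h\zeta)$ for $h\in H_b$. Then $f=1$ on $w_1$, and $f=0$ on each $w_s$ disjoint from $w_1$.

Extend $\lambda$ to a ring homomorphism $\Sym(A^{\otimes4})\to\Fp$. Then $u\otimes v\mapsto\lambda(v)u$ is a Lie algebra homomorphism $W\to\bigoplus_{k\ge1}\nil_k$, and the group corresponding to its target is $N_{w_1}$. The map $\widehat P\to P\to M^I_{bc}$ takes $N$ into $W$. Let $\tau\colon N\to W\to N_{w_1}$ be the composite, which is trivial on $\Lambda$. For $h\in H_b$, the image of $hx_b(t)h^{-1}$ in $W$ is $t\operatorname{Ad}(\rho_c(h))X_b\otimes h\zeta$, so
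\[
\tau\big(hx_b(t)h^{-1}\big)=\rho_c(h)\,x_b(f(h)t)\,\rho_c(h)^{-1}.
\]
Thus $\tau$ is the identity on $N_{w_1}$, and it is trivial on $N_{w_s}$ when $w_s\cap w_1=\emptyset$. If instead $w_s=gP_{I\setminus\{b,a\}}$ with $g\in w_1$, then $\rho_c(w_s)=gP_{I\setminus\{a,b,c\}}\subseteq w_s$, so again $\tau(N_{w_s})\le N_{w_s}$.
\end{proof}

\begin{proposition}\label{prop:short}
If $k\in\Lambda$ is a product $h_1\cdots h_\ell$ with $h_s\in H_{i_s}$ and $\ell\le6$, then $k=1$.
\end{proposition}

\begin{proof}
Call such a product a \emph{word of length $\ell$} with \emph{types} $i_1,\dots,i_\ell$. Given a choice of $b$, say that $k$ has \emph{pattern} $(w_1,\dots,w_r)$ if it is conjugate to an element of $N_{w_1}\cdots N_{w_r}$. Patterns can be rotated, and ``consecutive'' is always meant cyclically. We use three operations.

\emph{From words to patterns.} Set $a_s=\rho_b(h_1\cdots h_s)$, so $a_0=a_\ell=1$, and set $n_s=a_{s-1}h_sa_s^{-1}$. Then $k=n_1\cdots n_\ell$. If $i_s=b$ then $n_s=1$. Otherwise $n_s\in N_{w_s}$, where $w_s$ is the site of type $i_s$ containing both $a_{s-1}$ and $a_s$. So $k$ has a pattern with one site for each factor not of type $b$, and sites coming from consecutive factors meet.

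\emph{From patterns to words.} Suppose that all consecutive sites in a pattern $(w_1,\dots,w_r)$ meet. Choose $a_s\in w_s\cap w_{s+1}$, with indices modulo $r$. For $n_s\in N_{w_s}$, the element $a_{s-1}^{-1}n_sa_s$ lies in $H_c$, where $c$ is the type of $w_s$. So $k$ is conjugate to a word of length $r$ with the same types as the sites.

\emph{Reflection.} Suppose $n_1\cdots n_r\in\Lambda$ with $n_s\in N_{w_s}$ and $r\le5$. Proposition~\ref{prop:retract} gives $n_1=\tau(n_r)^{-1}\cdots\tau(n_2)^{-1}$ with $\tau(n_s)\in N_{w_s}$. If $r=1$ this says that $k=1$. Otherwise, substitute for $n_1$ and combine consecutive factors from the same site. This turns the pattern $(w_1,\dots,w_r)$ into
\[
(w_2),\qquad(w_2,w_3),\qquad(w_2,w_3,w_4,w_3),\qquad(w_2,w_3,w_4,w_5,w_4,w_3)
\]
for $r=2,3,4,5$ respectively.

Repeated reflection shows that $k=1$ whenever $k$ has a pattern with at most three sites. Taking $b=i_1$, this proves the proposition for $\ell\le4$.

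Next suppose that $k$ has a pattern with four sites, some consecutive pair of which meet. Rotate so that $w_3\cap w_4\ne\emptyset$. Two reflections give the pattern $(w_3,w_4,w_3,w_4)$, so $k$ is conjugate to a word of length $4$ and is trivial. This settles $\ell=5$, by taking $b=i_1$. It also settles $\ell=6$ when some type is repeated, by taking $b$ to be that type. Indeed, in both cases at most four factors are not of type $b$, and if there are four then two of them are consecutive.

Finally, suppose $\ell=6$ and the types are distinct. Taking $b=i_6$ gives a pattern $(w_1,\dots,w_5)$ with $w_s\cap w_{s+1}\ne\emptyset$ for $1\le s\le4$. In its reflection $(w_2,w_3,w_4,w_5,w_4,w_3)$ all consecutive sites meet. So $k$ is conjugate to a word of length $6$ with a repeated type, and is trivial.
\end{proof}

A complex is \emph{locally $7$-large} if the link of each non-empty simplex is $7$-large. Every $7$-large complex is locally $7$-large.

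\begin{cit}\label{cit:js}\cite[Corollary~1.5, Theorems~2.1 and~4.1]{js}
Let $Y$ be a finite, connected, locally $7$-large simplicial complex. If every closed edge path of length at most $6$ in $Y$ is null-homotopic, then $Y$ is $7$-large. In any case, the universal cover of $Y$ is contractible and its $1$-skeleton is Gromov hyperbolic.
\end{cit}

\begin{corollary}\label{cor:large}
The complex $Y(P)$ is $7$-large.
\end{corollary}

\begin{proof}
It is connected since the $H_i$ generate $P$. Its links are the complexes $Y(P_J)$ for $J\subsetneq I$, which are $7$-large by induction on $|I|$ (trivially so when $|J|\le1$). Its universal cover is the coset complex of $\widehat P$ with respect to the $H_i$; see \cite[Chapter~II.12]{bh}. Given a closed edge path $v_1,\dots,v_\ell$ with $\ell\le6$, choose $g_s\in v_s\cap v_{s+1}$, with indices modulo $\ell$. Then $h_s=g_{s-1}^{-1}g_s$ lies in $H_{i_s}$, where $i_s$ is the type of $v_s$, and $h_1\cdots h_\ell=1$ in $P$. By Proposition~\ref{prop:short} the same equation holds in $\widehat P$, so the path lifts to a closed path. Now apply Citation~\ref{cit:js}.
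\end{proof}

\section{Hyperbolic groups and applications}\label{sec:applications}

We can now assemble the results from the introduction. Given $d\ge2$, let $P$ be the group from Section~\ref{sec:construction} with $|I|=d+1$. The bound $D_{d+1}$ does not depend on $p$, so we are free to take $p$ as large as we like.

\begin{proof}[Proof of Theorem~\ref{thrm:complex}]
The complex $Y(P)$ is finite, connected, and pure of dimension $d$, and it is $7$-large by Corollary~\ref{cor:large}. Its links $Y(P_J)$ are connected for $|J|\ge2$. For $|J|=2$ they are $p$-regular bipartite graphs, with normalized second eigenvalue at most $\sqrt2\,p^{-1/8}$ by Lemma~\ref{lem:orthogonal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:schreier}]
Using Lemma~\ref{lem:orthogonal}, choose $p>d+1$ large enough that Theorem~\ref{thrm:covers} applies. Let $Y=Y(P)$ and $G_d=\pi_1(Y)$. By Corollary~\ref{cor:large} and Citation~\ref{cit:js}, $G_d$ is hyperbolic and $Y$ is aspherical. So $G_d$ is torsion-free of cohomological dimension at most $d$. The complex $Y$ has $|P|$ simplices of dimension $d$ and only $(d+1)|P|/p$ of dimension $d-1$. Hence $H^d(Y;\C)\ne0$, and the cohomological dimension is exactly $d$.

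The Schreier graph of an infinite-index subgroup of $G_d$ is quasi-isometric to the corresponding infinite connected cover of $Y$, so it has asymptotic dimension at least $d$ by Theorem~\ref{thrm:covers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:non_embed}]
Take $G=G_{n+1}$, which is non-elementary since it is torsion-free of cohomological dimension at least $2$. By Theorem~\ref{thrm:schreier} and Proposition~\ref{prop:finite_image}, every homomorphism $G\to nV$ has finite image.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:higher_T}]
Consider the Hilbert space of $G_d$-equivariant functions from the chambers of the universal cover of $Y$ to the space of $\pi$, with the norm obtained by summing over orbit representatives. Let $E_J$ average over $J$-residues for $J\ne I$, and let $E_I$ project onto the constant functions. The associated cochain complex computes $H^*(G_d;\pi)$, since $Y$ is aspherical. The proof of Lemma~\ref{lem:commute} applies unchanged. The complex splits into a part on $\ker E_I$, to which Lemma~\ref{lem:exact} applies, and a part on $\im E_I$. The latter is the cochain complex of a $d$-simplex with coefficients in the invariant vectors of $\pi$. Both parts are exact in degrees $1,\dots,d-1$.
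\end{proof}

\begin{remark}
The bound in Theorem~\ref{thrm:schreier} is attained by the Cayley graph. Indeed, for a non-trivial torsion-free hyperbolic group, the cohomological dimension and the asymptotic dimension both exceed the dimension of the boundary by one \cite{bm,bl}.
\end{remark}

\begin{remark}
The group in Theorem~\ref{thrm:non_embed} depends on $n$, and our argument says nothing about homomorphisms $G_d\to nV$ with $n\ge d$. In particular, the smallest example it gives for $2V$ has cohomological dimension $3$. We do not know whether every hyperbolic group of cohomological dimension $2$ embeds in $2V$.
\end{remark}

\end{document}
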